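\documentclass[10pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm, mathrsfs}
\usepackage[margin=1in]{geometry}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\Aff}{\mathbb A}
\newcommand{\adele}{\mathbf A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\frakg}{\mathfrak g}
\newcommand{\frakh}{\mathfrak h}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\lam}{\lambda}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\gen}{\mathrm{gen}}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
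\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On symmetric spaces and the average rank of pointed plane quartics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Order by height all smooth plane quartics over $\QQ$ with a marked rational point that is not a flex. We prove that the average rank of their Jacobians is at most $5/2$ and that, once a set of density zero is removed, the average size of the $2$-Selmer group is at most $6$. Selmer elements are parametrized by orbits on a cone over a symmetric space of type $E_7$, where the geometry of numbers is not available. We count these orbits by combining adelic equidistribution with a new treatment of the cusp, which uses Borel orbits and needs no case analysis.
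\end{abstract}

\tableofcontents

\section{Introduction}

Much of what is known about average ranks of Jacobians comes from counting lattice points in coregular representations, most of them supplied by graded Lie algebras (see, e.g., \cite{BS}, \cite{BG}, \cite{RT}, \cite{Laga}, \cite{BSW}). The plane quartics that have been reached in this way all have a rational flex. Thorne \cite{Tho16} showed that for a quartic with a general rational point, the representation is replaced by a symmetric space of type $E_7$. His tool was a passage from central extensions to Lie algebras, later generalized by Romano \cite{Romano}, and he asked whether the resulting nonlinear spaces have applications to arithmetic statistics. In this paper we count orbits in Thorne's space and deduce that the Jacobians of pointed plane quartics have bounded average rank.

To state the results, let $C$ be a smooth plane quartic over $\QQ$ and let $P\in C(\QQ)$ be a point that is not a flex. Then $C$ has an affine equation
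\begin{equation}\label{eqn-curve}
C_b:\quad y^3+x^2y^2-ax^4+(p_2x^2+p_3x+p_4)y+q_3x^3+q_4x^2+q_5x+q_6=0
\end{equation}
with $P=[0:1:0]$. The tuple $b=(a,p_2,p_3,p_4,q_3,\dots,q_6)$ is unique up to the action of $\QQ^\times$ for which $a$ has weight $2$ and $p_i,q_i$ have weight $i$ (see Section \ref{section-periods}). Let $\cF$ be the set of $b\in\ZZ^8$ such that $C_b$ is smooth and $p^{-1}\cdot b\notin\ZZ^8$ for every prime $p$. Thus $\cF/\{\pm1\}$ is the set of isomorphism classes of all such pairs $(C,P)$. Put
\begin{equation*}
\Ht(b)=\max\big(|a|^{1/2},|p_i|^{1/i},|q_i|^{1/i}\big),
\end{equation*}
and let $J_b$ be the Jacobian of $C_b$. Call $b$ \textit{generic} if the Galois group of $J_b[2]$ is $\Sp_6(\FF_2)$. The set $\cF^\gen$ of generic elements has density one in $\cF$. Our main result, Theorem \ref{thm-main}, says that
\begin{equation*}
\limsup_{X\to\infty}\frac{\sum_{b\in\cF^\gen,\ \Ht(b)<X}\#\Sel_2J_b}{\#\{b\in\cF^\gen\mid \Ht(b)<X\}}\le 6
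\qquad\text{and}\qquad
\limsup_{X\to\infty}\frac{\sum_{b\in\cF,\ \Ht(b)<X}\rank J_b(\QQ)}{\#\{b\in\cF\mid \Ht(b)<X\}}\le \frac52 .
\end{equation*}
The constant $6=2\cdot3$ is the one suggested by the heuristics of Poonen and Rains \cite{PR} once the rational divisor class $K_C-4P$ is taken into account. We do not prove a matching lower bound.

The closest earlier result is that of Laga \cite{Laga}, who bounds the average size of the $2$-Selmer group when $P$ is a flex or a hyperflex. Such pairs lie on a divisor in the moduli space of pointed quartics, and (\ref{eqn-curve}) describes its complement. Point counting on symmetric varieties was brought into arithmetic statistics by Shankar, Siad, and Swaminathan \cite{SSS}, who treat ternary quadratic forms of fixed determinant.

Our count takes place on a variety $Y$ of dimension $71$ with an action of $G=\SL_8/\mu_4$. It is fibered over the $a$-line in symmetric spaces for $E_7$. In the main body of a fundamental domain for $G$, the rational points of the fibers equidistribute as $a$ grows. This is a phenomenon of the kind studied in \cite{EO}, and we derive it from a theorem of Einsiedler, Margulis, Mohammadi, and Venkatesh \cite{EMMV}.

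The main difficulty is the cusp. In a representation one handles it by listing the sets of coordinates that can vanish, and on $Y$ there are no suitable coordinates. We stratify $Y$ by the orbits of a Borel subgroup of $E_7$ and bound the number of rational points on a stratum by the integral of a contraction of the volume form. We then prove a dichotomy: either this bound is good enough, or the rational points of the stratum lift to a finite \'etale cover of the regular semisimple locus. A computation in an affine Artin group shows that points of the second kind account for at most two Selmer elements on average. The others account for at most four, the Tamagawa number of $G$.

\subsection{Structure of the paper}
Section \ref{section-Y} defines $Y$, constructs a section of its quotient map, and estimates local volumes. In Section \ref{section-quartics} we identify the quotient with the space of equations (\ref{eqn-curve}), attach integral orbits to Selmer elements, and bound the number of orbits that come from \'etale covers. Section \ref{section-cusp} contains the estimate in the cusp, and Section \ref{section-count} completes the orbit count. In Section \ref{section-applications} we apply the count to Selmer groups, ranks, and rational points.

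\subsection{Conventions and notation}
We write $\adele$ for the adeles of $\QQ$. For a semisimple or unipotent group $L$ over $\QQ$, we give $[L]=L(\QQ)\backslash L(\adele)$ its Tamagawa measure, of total mass $\tau(L)$. An object over $\QQ$ has a model over $\ZZ_p$ for all large $p$, and ``for large $p$'' means that we discard the finitely many primes at which some fixed construction fails to spread out. The letter $C$, when it is not a curve, is a positive constant that may change from line to line. Constants never depend on $X$, $a$, $p$, or the torus element $s$ of Section \ref{section-cusp}. Thin sets are meant in the sense of \cite{Serre}.

\section{A symmetric variety of type $E_7$}\label{section-Y}

\subsection{The variety $Y$}

Let $\Lambda$ be the root lattice of type $E_7$, with simple roots $\al_i$ and fundamental weights $\varpi_i\in\Lambda^\vee$ numbered as in Bourbaki, and let $W$ be its Weyl group. Let $H$ be the split simply connected group of this type over $\QQ$, with maximal torus $T$, Lie algebra $\frakh$, and Chevalley basis $(X_\al)$. Put $\bar H=H/\mu_2$. Let $\theta$ be the involution of $H$ that inverts $T$ and sends $X_\al$ to $X_{-\al}$ or $-X_{-\al}$ according as $\al$ has odd or even height. Put
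\begin{equation*}
\sigma(h)=\theta(h)^{-1},\qquad G=H^\theta/\mu_2\subset\bar H .
\end{equation*}
Geometrically $G$ is $\SL_8/\mu_4$, and $\frakh/\frakg$ is its irreducible representation $\wedge^4$ (see \cite[Section 3.2]{Laga}). In particular $G$ is a maximal connected subgroup of $\bar H$. The highest roots of $E_7\supset D_6\supset D_4$, together with $\al_2,\al_3,\al_5,\al_7$, are seven orthogonal roots of odd height. The corresponding elements $X_\al+X_{-\al}$ span the Lie algebra of a split torus $S\subset G$ of rank $7$. Thus $G$ is split, and $S$ is a maximal torus of both $G$ and $\bar H$.

Let $\hat H=(\Gm\times H)/\mu_2$, with elements written $[u,h]$, and let $\hat T$ be the image of $\Gm\times T$. Extend $\sigma$ to $\hat H$ by letting it fix $\Gm$. The characters of $\hat T$ are the pairs $(k,\lam)\in\ZZ\times\Lambda^\vee$ with $k$ even exactly when $\lam\in\Lambda$. A basis is given by $\nu=(2,0)$ and $f_i=(e_i,\varpi_i)$, where $e_i=2(\varpi_i,\varpi_7)$. We have
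\begin{equation*}
(e_1,\dots,e_7)=(2,3,4,6,5,4,3),\qquad \textstyle\sum e_i=27 .
\end{equation*}
Let $(\rho_i,V_i)$ be the irreducible representation of $\hat H$ of highest weight $f_i$, and fix a lattice in each $V_i$. The map $(\nu,\rho_1,\dots,\rho_7)$ embeds $\hat H$ as a closed subvariety of the open set $\nu\neq0$ in
\begin{equation*}
\MM=\Aff^1\times\textstyle\prod_i\End(V_i).
\end{equation*}
The formula $h*m=hm\sigma(h)$ defines a linear action of $\bar H$ on $\MM$ that fixes $\nu$, and $G$ acts by conjugation. There is a commuting action of $\Gm$ with weights $2,e_1,\dots,e_7$. Define the closed subvariety
\begin{equation*}
Y=\{[u,h\sigma(h)]\}\subset\hat H ,
\end{equation*}
and write $Y_a$ for the fiber $\nu=a$. Note that $\hat T\subset Y$, and that each $Y_a$ is geometrically the symmetric space $\bar H/G$.

Let $\pi=(\nu,\tr\rho_1,\dots,\tr\rho_7):\MM\to B=\Aff^8$. The open set $B^\circ=\{\nu\ne0\}$ is $\hat T/W$. A superscript $\rs$ denotes the regular semisimple locus in $Y$, $\hat T$, or $B^\circ$. The map $\hat T^\rs\to B^\rs$ is a $W$-torsor, and $B^\circ\setminus B^\rs$ is an irreducible hypersurface with inertia generated by a reflection. We use the following geometric facts from \cite{Richardson} (see also \cite[Section 1]{Tho16}). The semisimple part of any element of $Y$ is $G$-conjugate to an element of $\hat T$. There is an exact sequence
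\begin{equation*}
1\to Z_0\to N_G(T)\to W\to1,\qquad Z_0=T[2]/\mu_2=\Lambda/2\Lambda^\vee .
\end{equation*}
The fibers of $Y^\rs\to B^\rs$ are $G$-orbits, and the stabilizer of a point of $\hat T^\rs$ is $Z_0$. Recall also that the positive roots map bijectively to the nonzero vectors of the symplectic space $Z_0\simeq\FF_2^6$, and that $W$ maps onto $\Sp_6(\FF_2)$.

\begin{Lem}\label{lem-basic}
\begin{enumerate}
\item[1.] The stabilizer in $G$ of a geometric point of $Y^\rs$ lies in no proper parabolic subgroup.
\item[2.] If $a\in\QQ^\times$ is not a square and $m\in Y_a(\QQ)$, then the stabilizer $L_m\subset\bar H$ is an outer form of $G$ that becomes inner over $\QQ(\sqrt a)$.
\item[3.] The weights of each $\rho_i$, viewed as functions on $\hat T$, are integral over $\QQ[B]$.
\item[4.] For every place $v$ and bounded set $\Sigma\subset B(\QQ_v)$, some compact subset of $\MM(\QQ_v)$ meets every $G(\QQ_v)$-orbit in $Y^\rs(\QQ_v)$ above $\Sigma$.
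\end{enumerate}
\end{Lem}

\textit{Proof}. The algebra $\frakg$ is spanned by the vectors $X_\al+\theta X_\al$, on which $Z_0$ acts by nontrivial characters. So $\frakg^{Z_0}=0$. A finite subgroup of a proper parabolic lies in a Levi subgroup and therefore centralizes a nontrivial torus. This proves part 1.

For part 2, write $m=h*[u,1]$ over $\bar\QQ$ with $u^2=a$. Then $L_m$ is the twist of $G$ by the cocycle $\gamma\mapsto h^{-1}\gamma(h)$. Its values normalize $G$, and they lie in $G$ exactly when $\gamma(u)=u$. The centralizer of $G$ in $\bar H$ lies in $S\subset G$, so the other values act by outer automorphisms.

The coefficients of the characteristic polynomial of $\rho_i$ are sums of $W$-orbits of characters $(k,\lam)$ with $\lam$ dominant and $k\ge2(\lam,\varpi_7)$. Such a character is a monomial in $\nu,f_1,\dots,f_7$ with nonnegative exponents, and the inequality persists when $\lam$ is lowered. Induction on $\lam$ shows that the orbit sums lie in $\QQ[B]$, giving part 3.

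The centralizer in $\hat H$ of a point of $Y^\rs(\QQ_v)$ is a torus geometrically $G$-conjugate to $\hat T$. Such tori are the $\QQ_v$-points of $G/N_G(T)$, so they form finitely many $G(\QQ_v)$-orbits. In each of them the preimage of $\Sigma$ is bounded in $\MM(\QQ_v)$ by part 3. \qed

\subsection{A section of the quotient map}

The next result is a symmetric form of Steinberg's cross section.

\begin{Prop}\label{prop-section}
The map $\pi:Y\to B^\circ$ has a section $\kappa$ defined over $\QQ$.
\end{Prop}

\textit{Proof}. On the subgroup $\SL_2$ attached to $\al_i$, the map $\sigma$ is transposition followed by conjugation by $\mathrm{diag}(1,-1)$. Given a parameter $c_i$, define elements of this subgroup by
\begin{equation*}
h_i=\begin{pmatrix}(c_i+1)/2&(c_i-1)/2\\1&1\end{pmatrix},\qquad g_i=h_i\sigma(h_i)=\begin{pmatrix}c_i&-1\\1&0\end{pmatrix}.
\end{equation*}
Let $h_+,g_+$ be the products over $i\in\{1,4,6\}$ and $h_-,g_-$ the products over $i\in\{2,3,5,7\}$. The factors in each product commute. Let $t(a)\in\hat T$ be the point with $\nu=a$ and all $f_i=1$. Then $\al_i(t(a))=1$ for $i\neq7$, so $t(a)$ commutes with $\sigma(h_+)$. Hence
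\begin{equation*}
(\sigma(h_-)h_+)*t(a)=\sigma(h_-)\,g_+t(a)\,h_-
\end{equation*}
lies in $Y_a$ and is conjugate to $g_-g_+t(a)$.

By the computation in \cite[Section 7]{Steinberg}, the trace of $g_-g_+$ on the diagonal block of $V_i$ of weight $\lam$ is zero unless $\lam$ is dominant, and is then a constant times $\prod_jc_j^{(\lam,\al_j)}$. The element $t(a)$ acts on this block by a power of $a$. Thus $\tr\rho_i(g_-g_+t(a))$ equals $c_i$ plus a polynomial in $a^{\pm1}$ and those $c_j$ for which $\varpi_j$ has smaller height than $\varpi_i$. So $\pi$ maps the space of parameters $(a,c_1,\dots,c_7)$ isomorphically onto $B^\circ$. \qed

\subsection{Volumes}

Let $N\subset H$ be the maximal unipotent subgroup given by the negative roots. We also write $f_i$ for the highest matrix coefficient of $\rho_i$, and we put $f=\prod f_i$. The set $f\ne0$ in $\hat H$ is the big cell $N\hat T\sigma(N)$. By uniqueness of this factorization, $(n,t)\mapsto n*t$ identifies $N\times\hat T$ with the set $f\neq0$ in $Y$. On it define
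\begin{equation*}
\omega_Y=dn\wedge d\nu\wedge df_1\wedge\dots\wedge df_7 .
\end{equation*}
This form is invariant under $N$. It is invariant under $T$ because $2\sum\varpi_i$ is the sum of the positive roots. Since $NT$ has a dense orbit on $Y_a$, the form $\omega_a=\omega_Y/d\nu$ is a multiple of the $\bar H$-invariant volume form of $Y_a$. So $\omega_Y$ extends to a nowhere vanishing $\bar H$-invariant form on $Y$. It has weight $29$ under $\Gm$. Volumes in $Y(\QQ_v)$ and $Y_a(\QQ_v)$ are taken with respect to $|\omega_Y|$ and $|\omega_a|$. Fix invariant volume forms $dg$ on $G$ and $db$ on the affine space $B$, both over $\QQ$.

\begin{Lem}\label{lem-jacobian}
The pullback of $\omega_Y$ by $(g,b)\mapsto g*\kappa(b)$ is $c\,dg\wedge db$ for a constant $c\in\QQ^\times$. In particular $G\times B^\circ\to Y$ is \'etale.
\end{Lem}

\textit{Proof}. A priori $c$ is a function on $B^\circ$. On $B^\rs$ it is the ratio of $\omega_Y$ to the form built from $dg$ along the orbits and $\pi^*db$. So it has weight $29-29=0$, and it may be computed on $G\times\hat T$. The Lie algebra of the stabilizer in $\bar H$ of $t\in\hat T$ is spanned by the vectors $X_\al+\al(t)^{-1}\theta X_\al$. Modulo these we have $X_\al+\theta X_\al\equiv(1-\al(t))X_\al$. Thus the Jacobian of $G\times\hat T\to Y$ is a unit times $\prod_{\al>0}(1-\al)$. The same is true of the Jacobian of $\hat T\to B^\circ$. Hence $c$ is a unit on $B^\circ$ of weight $0$, and so is constant. \qed

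We need bounds for the volumes of the fibers that stay uniform as $a\to0$.

\begin{Lem}\label{lem-volume}
If $\cK\subset\MM(\QQ_v)$ is compact, then $\vol(Y_a(\QQ_v)\cap\cK)$ is bounded independently of $a\in\QQ_v^\times$. Moreover $\vol(Y_a(\QQ_p)\cap\MM(\ZZ_p))$ is at most $1+C/p$ for all $a$, and at most $1+C/p^2$ for $a\in\ZZ_p^\times$.
\end{Lem}

\textit{Proof}. Regard $\varpi=\sum\varpi_i$ as an element of $\frakh^*$ vanishing on the root spaces. At a point $m=n*t$, the logarithmic derivative of $f$ along $\xi\in\frakh$ is $2\varpi(\Ad(n^{-1})\xi)$. Since $\varpi$ is regular, $n\mapsto\Ad^*(n)\varpi$ is a closed immersion. So a bound for the logarithmic derivatives of $f$ at $m$ gives a bound for $n$, and for large $p$ their integrality gives $n\in N(\ZZ_p)$.

The functions $h\mapsto f(h*m)$, for $m\in Y$, are nonzero and lie in a fixed finite-dimensional space of regular functions on $\bar H$. Let $\Omega$ be a compact neighborhood of the identity in $\bar H(\QQ_v)$. By compactness of the unit sphere in this space, each of these functions is nonvanishing with logarithmic derivatives at most $C$ on at least half of $\Omega$. So for each $m\in Y_a(\QQ_v)\cap\cK$, at least half of the $h\in\Omega$ move $m$ into a fixed region in which $n$ and the $f_i$ are bounded. The volume of this region for $|dn\,df_1\cdots df_7|$ is independent of $a$, and the first claim follows from Fubini's theorem.

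For large $p$, take $\Omega=\bar H(\ZZ_p)$ and scale the function so that it is integral and nonzero modulo $p$. It is then a unit outside a proportion $O(1/p)$ of $\Omega$. The region $n\in N(\ZZ_p)$, $f_i\in\ZZ_p$ has volume $1$, which gives the second claim. If $a$ is a unit, we are measuring the $\ZZ_p$-points of a smooth homogeneous space of $\bar H$ with connected semisimple stabilizer $L$. By Lang's theorem the volume is $p^{-70}\#\bar H(\FF_p)/\#L(\FF_p)=1+O(p^{-2})$. \qed

\section{Pointed plane quartics}\label{section-quartics}

\subsection{Periods}\label{section-periods}

Let $P$ be a smooth point, not a flex, on a plane quartic over a field of characteristic zero. Move $P$ to $[0:1:0]$ and its tangent line to $z=0$. The monomials $y^4$ and $xy^3$ then do not occur, and the coefficients of $y^3z$ and $x^2y^2$ are nonzero, so we may scale them to be $1$. A unique substitution $x\mapsto x+r_1z$, $y\mapsto y+r_2x+r_3z$ removes $x^3y$, $xy^2z$, and $y^2z^2$. The result is the homogenization $F_b$ of (\ref{eqn-curve}), and the only remaining freedom is $(x,y)\mapsto(ux,u^2y)$.

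Let $B'$ be the space of tuples $b$. Its weights $2,2,3,3,4,4,5,6$ agree with those of $B$. Let $Z\subset G\times B^\circ$ be the stabilizer of $\kappa$. It is \'etale over $B^\circ$ by Lemma \ref{lem-jacobian}, and over $B^\rs$ it is the twist of $Z_0$ by the $W$-torsor $\hat T^\rs$. The following proposition is a homogeneous version of Looijenga's description of pointed quartics \cite{Loo93}. Explicit formulas for fixed $a$ were found by Kumar and Shioda \cite{KS}.

\begin{Prop}\label{prop-periods}
There is a $\Gm$-equivariant isomorphism $B'\simeq B$ over $\QQ$ under which $a=\nu$. For $b\in B^\circ$, the curve $C_b$ is smooth if and only if $b\in B^\rs$. The relative Jacobian $J\to B^\rs$ satisfies $J[2]\simeq Z|_{B^\rs}$.
\end{Prop}

\textit{Proof}. Suppose that $a\neq0$ and $C_b$ is smooth. Let $\mathscr S$ be the del Pezzo surface $w^2=F_b$. A marking identifies $\Pic\mathscr S$ with the character group of $\hat T$, taking $-K_{\mathscr S}$ to $\nu$ and the $56$ lines to the characters $(1,\lam)$ with $\lam\in W\varpi_7$. The markings form a $W$-torsor. The anticanonical curve $z=0$ is the nodal curve $w^2=x^2(y^2-ax^2)$, and $\zeta=(xy+w)/x^2$ identifies its smooth locus with $\Gm$. Restricting divisors to this curve and multiplying the values of $\zeta$ gives a homomorphism $\Pic\mathscr S\to\Gm$, that is, a point $t\in\hat T$. If $\ell,\ell'$ are the lines above a bitangent through $[1:y_0:0]$, then
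\begin{equation}\label{eqn-slopes}
t(\ell)\,t(\ell')=a,\qquad t(\ell)+t(\ell')=2y_0 .
\end{equation}
So $b\mapsto\pi(t)$ is a $\Gm$-equivariant rational map $B'\dashrightarrow B$ over $\QQ$ with $\nu=a$. It is dominant, since a general $t$ is obtained by blowing up seven points on a nodal cubic.

We show that it has no poles. Fix a prime divisor of $B'$ and extend its valuation to an algebraic closure. If the slope $y_0$ of a bitangent is not integral, then the bitangent reduces to a line through the smooth point $P$ on which $F_b$ is a square. This line must be $z=0$, and so $a$ reduces to zero. Thus along any divisor other than $a=0$, all the $t(\ell)$ are units by (\ref{eqn-slopes}). The lines generate $\Pic\mathscr S$, so there is no pole.

At the generic point of $a=0$ the curve is smooth, because a point of contact of an ordinary bitangent is not a flex. So the marking is unramified and at most one slope is not integral. The valuation of $t$ on $(k,\lam)$ is an integer $k/2+(\lam,\lam_0)$, where $\lam_0\in\Lambda^\vee\setminus\Lambda$ may be taken dominant. Then $(\varpi_7,\lam_0)\ge3/2$, so the exceptional bitangent corresponds to $\pm\varpi_7$. By (\ref{eqn-slopes}), $|(\lam,\lam_0)|\le1/2$ for the other $\lam\in W\varpi_7$. The $27$ of these with $(\lam,\varpi_7)=1/2$ span $\Lambda\otimes\QQ$ and have sum $9\varpi_7$, which forces $\lam_0=\varpi_7$. By the definition of $e_i$, all weights of $\rho_i$ then have nonnegative valuation, and again there is no pole.

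We now have a dominant graded polynomial map between affine spaces with the same positive weights. Its Jacobian has weight zero, so is a nonzero constant, and a graded map with invertible linear part is an isomorphism.

The classical isomorphism $J_b[2]\simeq\Lambda/2\Lambda^\vee$ attached to a marking \cite[IX.1]{DO} gives $J[2]\simeq Z$ wherever both are defined. For $a\ne0$, any singular point of $C_b$ lies in the affine plane. Imposing a singularity at a given point determines $p_4,q_5,q_6$, so the singular curves form an irreducible closed subset of $B^\circ$. It contains the hypersurface $B^\circ\setminus B^\rs$, along which $Z|_{B^\rs}$ is ramified. So the two are equal. \qed

From now on we identify $B'$ with $B$, and we use the coefficients of (\ref{eqn-curve}) to define $B(\ZZ)$ and $db$.

\subsection{Orbits and integral representatives}

Let $k$ be a field of characteristic zero and $b\in B^\rs(k)$. Using $\kappa(b)$ as base point, the $G(k)$-orbits in $Y(k)$ above $b$ correspond to the kernel of
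\begin{equation}\label{eqn-ait}
H^1(k,J_b[2])\to H^1(k,G).
\end{equation}
An orbit is \textit{soluble} if its class comes from $J_b(k)/2J_b(k)$. A version of part 1 of the next theorem is proved in \cite{Tho16} using theta groups. We prove both parts together by adapting the purity method of \cite{RT} and \cite{Laga}. The new feature is the divisor $a=0$, which lies at infinity in the torus.

\begin{theorem}\label{thm-orbits}
\begin{enumerate}
\item[1.] The kernel of (\ref{eqn-ait}) contains $J_b(k)/2J_b(k)$. If $k=\QQ$, it contains $\Sel_2J_b$.
\item[2.] For large $p$ and all $b\in B(\ZZ_p)\cap B^\rs(\QQ_p)$, every soluble $G(\QQ_p)$-orbit above $b$ meets $\MM(\ZZ_p)$.
\end{enumerate}
\end{theorem}

By a \textit{pair} over a scheme we mean a $G$-torsor together with an equivariant map to $\MM$. Twisting $\kappa$ by the $Z$-torsor $[2]:J\to J$ gives a pair over the total space $J$. Let $\cH\to B$ be the relative Hilbert scheme of length-three subschemes $D$ of the projective curves $C_b$, and let $\cH^\rs$ be the preimage of $B^\rs$. The birational morphism $\cH^\rs\to J$ given by $D\mapsto D-3P$ yields a pair over $\cH^\rs$.

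\begin{Lem}\label{lem-extend}
The scheme $\cH$ is smooth over $\QQ$, and the pair over $\cH^\rs$ extends to an open subset $\cH'$ whose complement has codimension at least two.
\end{Lem}

\textit{Proof}. Every subscheme of $\PP^2$ of length at most five imposes independent conditions on quartics. So the relative Hilbert scheme over the space $\PP^{14}$ of all quartics is a projective bundle over the smooth variety $\mathrm{Hilb}^3(\PP^2)$. Its map to $\PP^{14}$ is smooth unless the quartic is singular at a point of $D$. This is two further conditions if $D$ is reduced, and at least one if $D$ is curvilinear. The nonreduced $D$ have codimension one and the noncurvilinear $D$ have codimension four, so the map is smooth outside codimension two. The normal form of Section \ref{section-periods} shows that $\PGL_3\times B\to\PP^{14}$ is smooth. By base change, $\cH$ is smooth and $\cH\to B$ is smooth outside codimension two.

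Let $R$ be the local ring at the generic point of a divisor of $\cH$ outside $\cH^\rs$, and let $b\in B(R)$ be the corresponding point. By the above, $b$ meets either $B^\circ\setminus B^\rs$ or $\{a=0\}$ transversally at its generic point. Let $R'$ be the strict henselization of $R$, and let $K\subset K'$ be the fraction fields.

In the first case the special fiber of $C_b$ is irreducible with one node, since such quartics occur in the family. The total space of (\ref{eqn-curve}) over $B^\circ$ is smooth, so $C_b$ is regular. In the second case $C_b$ is smooth over $R$. In both cases the N\'eron model of $J_b$ has connected special fiber \cite[Section 9.6]{BLR}, so $J_b(K')$ is $2$-divisible. Our pair over $K$ is therefore the twist of $\kappa(b)$ by a cocycle $\Gal(K'/K)\to Z(K')$. By \'etale descent, it extends to $R$ provided that there is a coset $gG(R')\subset G(K')$, stable under $\Gal(K'/K)$ and $Z(K')$, such that $g^{-1}*\kappa(b)\in\MM(R')$.

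Case 1: the divisor $B^\circ\setminus B^\rs$.

We take $g=1$, and must show that $Z(K')=Z(R')$. The group $Z(K')$ is the fixed space of a reflection on $Z_0$, which has order $32$. After conjugation, the reduction of $\kappa(b)$ has semisimple part $t\in\hat T$, killed by just one pair of roots $\pm\al$. The subgroup $\ker\al\subset Z_0$, of order $32$, centralizes the connected group $Z_H(t)$ and so fixes the unipotent part too. Since $Z$ is \'etale, $\#Z(R')\ge32$, as required.

Case 2: the divisor $a=0$.

The elements $g$ with $g^{-1}*\kappa(b)\in\hat T$ form an $N_G(T)$-torsor over $B^\rs$. We claim that it is unramified along $a=0$, and we may check this over $\bar\QQ$. In the proof of Proposition \ref{prop-periods} we saw that the quotient $W$-torsor is unramified there. So the inertia group is a cyclic subgroup of $Z_0$, of order at most two. It is normalized by the decomposition group.

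To find the latter, note that in the coordinates $(\nu,f_i)$ the map $\pi$ extends from $\hat T$ to $\Aff^1\times\Gm^7$. On $\nu=0$ the functions $\tr\rho_i$ have leading terms $f_i$, so this divisor dominates $\{a=0\}$. It is stable under the group $W(E_6)$ that fixes the cocharacter $t(a)$. Hence a decomposition group maps onto a subgroup of $W$ containing $W(E_6)$. The roots of $E_6$ span $Z_0$, so $W(E_6)$ fixes no nonzero vector, and the claim follows.

Thus the torsor has a $K'$-point $g$. The coset $gG(R')$ does not depend on the choice of $g$, because $N_G(T)(K')\subset G(\bar\QQ)\subset G(R')$. So it has the required stability. Finally $g^{-1}*\kappa(b)\in\MM(R')$ by part 3 of Lemma \ref{lem-basic}. \qed

\textit{Proof of Theorem \ref{thm-orbits}}. Since $H^1(k,\SL_8)$ is trivial, a $G$-torsor over a field is trivial exactly when its class in $H^2(k,\mu_4)\subset\Br k$ vanishes. Consider the open subset of $\cH$ on which $D$ is given by $u(x)=0$, $y=r(x)$, with $u$ monic cubic and $\deg r\le2$. The condition $D\subset C_b$ determines $q_4,q_5,q_6$, so this subset is $\Aff^{11}$. By Lemma \ref{lem-extend} and purity of the Brauer group, the Brauer class of our torsor extends to $\Aff^{11}$ and so comes from $\Br\QQ$. As $J$ is smooth and birational to $\Aff^{11}$, the class on $J$ is constant. It vanishes on the zero section, so it is zero. This proves the first assertion of part 1. The second follows from the Hasse principle for $\Br\QQ$.

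For part 2, spread out Lemma \ref{lem-extend}. Every point of $J_b(\QQ_p)$ has the form $D-3P$ with $D$ effective, and $(b,D)$ extends to a point of $\cH(\ZZ_p)$ by properness. Let $A$ be the local ring of $\cH_{\ZZ_p}$ at its reduction, $\mathfrak m$ the maximal ideal, and $I$ the ideal of the section. Then $A$ is regular and $A/I=\ZZ_p$. We have a pair outside a closed set $\Xi\subset\Spec A$ of codimension at least two, with $I\notin\Xi$.

If $\dim A>2$, prime avoidance gives an element of $I\setminus\mathfrak m^2$ that vanishes on no positive-dimensional component of $\Xi$. Dividing by it preserves all of these properties, so we may assume that $\dim A=2$. A torsor under a reductive group on the punctured spectrum then extends to $A$ \cite[Th\'eor\`eme 6.13]{CTS}, and the map to $\MM$ extends by normality. Restricting to $A/I$ gives a pair over $\ZZ_p$. Its torsor is trivial by Lang's theorem, so it gives a point of $\MM(\ZZ_p)$ in the required orbit. \qed

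\subsection{Special orbits}

By an \textit{exceptional cover} we mean a $G$-equivariant finite \'etale map $E\to Y^\rs$ over $\QQ$ such that, for every geometric point $m$, no point of the fiber $E_m$ is fixed by the whole stabilizer of $m$. In Section \ref{section-dichotomy} we will specify a finite set of exceptional covers. A point of $Y^\rs(\QQ)$ is \textit{special} if it lifts to a rational point on one of them. This depends only on its $G(\QQ)$-orbit.

\begin{Lem}\label{lem-H1}
The group $H^1(B^\rs,Z)$ has order at most two.
\end{Lem}

\textit{Proof}. Since $Z_0^W=0$, inflation and restriction show that this group injects into $H^1(\pi_1(B^\rs(\CC)),Z_0)$. The space $B^\rs$ is a $\Gm$-bundle over the orbifold quotient by $W$ of the regular locus of the adjoint torus. By van der Lek's theorem (\cite{Lek}, see also \cite{Loo98}), the fundamental group of this orbifold is $\mathrm{Art}\rtimes\ZZ/2\ZZ$. Here $\mathrm{Art}$ is the Artin group of the affine $E_7$ diagram, its generators $t_0,\dots,t_7$ act on $Z_0$ as the reflections in $\al_0,\dots,\al_7$ (with $\al_0$ the lowest root), and $\ZZ/2\ZZ$ acts by the symmetry of the diagram. The loop in the fiber is central. Using $Z_0^W=0$ twice more, our group injects into the invariants of the symmetry on $H^1(\mathrm{Art},Z_0)$.

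Let $z$ be a cocycle on $\mathrm{Art}$. For $j\ge2$ the generators $t_0$ and $t_j$ commute, so
\begin{equation*}
(z(t_0),\al_j)\,\al_j=(z(t_j),\al_0)\,\al_0 ,
\end{equation*}
and both sides vanish. The roots $\al_2,\dots,\al_7$ span $\al_0^\perp$ in $Z_0$. Hence $z(t_0)\in\{0,\al_0\}=(t_0-1)Z_0$, which says that the class of $z$ is trivial on $\langle t_0\rangle$. All the $t_i$ are conjugate, so $z(t_i)=\epsilon_i\al_i$ for some $\epsilon_i\in\FF_2$.

The coboundaries are the cocycles with $\epsilon_i=(\lam,\al_i)$ for some $\lam\in Z_0$. The linear relations among the $\al_i$ in $Z_0$ are spanned by $\al_2+\al_5+\al_7$ and $\al_2+\al_3+\al_0$. So the class of $z$ is determined by $(\epsilon_2+\epsilon_5+\epsilon_7,\ \epsilon_2+\epsilon_3+\epsilon_0)$. The symmetry exchanges these two coordinates. \qed

\begin{Prop}\label{prop-special}
The number of special orbits above a generic $b\in B^\rs(\QQ)$ is bounded, and it is at most two for generic $b$ outside a thin set.
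\end{Prop}

\textit{Proof}. Let $E$ be one of the covers. Then $E_1=\kappa^*E$ is finite \'etale over $B^\rs$ and has an action of $Z$. Suppose that $m=g*\kappa(b)$ is rational, with $g\in G(\bar\QQ)$, and that $e\in E_m(\QQ)$. The $Z_b$-orbit of $g^{-1}e$ is stable under the Galois group, so it is a rational point of $E_1/Z$ above $b$. The stabilizer of $g^{-1}e$ is a proper Galois submodule of $Z_b$, so it is zero. The orbit is therefore a $Z_b$-torsor, and its class is that of $m$. This bounds the number of special orbits by the sum of the degrees of the covers.

For $b$ outside a thin set, every rational point of $E_1/Z$ above $b$ lies on a connected component of degree one over $B^\rs$. For the point just constructed, the preimage of this component in $E_1$ is a $Z$-torsor over $B^\rs$. So the class of $m$ is the specialization of an element of $H^1(B^\rs,Z)$, and Lemma \ref{lem-H1} applies. \qed

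\section{Counting in the cusp}\label{section-cusp}

Fix a Borel subgroup $Q_G\supset S$ of $G$, and let $\delta$ be the product of its positive roots. Let $S^+$ be the set of $s\in S(\RR)^\circ$ with $\be(s)\ge1$ for each simple root $\be$ of $G$, and put $\|s\|=\max_\be\be(s)$. Every $s\in S^+$ is dominant for one of the finitely many Borel subgroups $Q$ of $\bar H$ that contain $Q_G$. Write $Q=SU$ with $U$ unipotent, and put $\hat Q=Q\times\Gm$. Symmetric spaces are spherical, so $\hat Q$ has finitely many geometric orbits on $Y$.

A \textit{box} is a product $\cK=\prod\cK_v\subset\MM(\adele)$ of compact sets with $\cK_p=\MM(\ZZ_p)$ for almost all $p$. We let $X\ge2$ and $s\in S^+$ act on the real component, through $\Gm$ and $\bar H$ respectively.

\subsection{Rational points on a Borel orbit}

Let $\cO$ be a $\hat Q$-orbit of codimension $r$ that has a rational point. Elements of $\frakh$ define vector fields on $Y$. For $\xi\in\wedge^r\frakh$, let $\omega_\xi$ be the restriction to $\cO$ of the contraction of $\omega_Y$ with $\xi$. It is a form of top degree on $\cO$. Fix a projective $\hat Q$-equivariant resolution $\tilde\cO$ of the closure of $\cO$ in $Y$ that is an isomorphism over $\cO$. Since $\omega_\xi$ comes from a form on $Y$, it is regular on $\tilde\cO$.

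\begin{Lem}\label{lem-crofton}
Given $\xi$ and a box $\cK$, there is a constant $C$ such that for all $a\in\QQ^\times$, all $p$, and all $X$,
\begin{equation*}
\int_{\cO(\QQ_p)\cap\cK_p,\ |\nu|_p=|a|_p}|\omega_\xi|\le C|a|_p,
\qquad
\int_{\cO(\RR)\cap X\cK_\infty,\ |\nu|\le2|a|}|\omega_\xi|\le C|a|X^{27}.
\end{equation*}
\end{Lem}

\textit{Proof}. Nilpotent elements span $\frakh$, so we may assume that $\xi=\xi_1\wedge\dots\wedge\xi_r$ with each $\xi_i$ nilpotent. Consider the map
\begin{equation*}
\Aff^r\times\cO\to Y,\qquad (u,m)\mapsto\exp(u_1\xi_1)\cdots\exp(u_r\xi_r)*m .
\end{equation*}
It preserves $\nu$. For fixed $m$, the pullback of $\omega_Y$ is a polynomial in $u$ of bounded degree whose value at $u=0$ is $du\wedge\omega_\xi$. The absolute value at $0$ of such a polynomial is at most $C$ times the integral of its absolute value over $[0,1]^r$ or $\ZZ_p^r$. Here $C$ is independent of $p$, because a primitive polynomial is a unit outside a set of measure $O(1/p)$.

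On the locus where the map is \'etale, its fibers have bounded size. So each integral in the lemma is at most $C$ times the volume of the corresponding subset of $Y(\QQ_v)$, with $\cK$ replaced by a larger box. These volumes are bounded as claimed by Lemma \ref{lem-volume}, since $\omega_a$ has weight $27$. \qed

\begin{Prop}\label{prop-orbitcount}
Suppose that $S$ acts on $\xi\in\wedge^r\frakh$ by a character $\chi^{-1}$ and that $\omega_\xi\neq0$. Let $\cK$ be a box and $\epsilon>0$. Then for all $a\in\QQ^\times$ and all $s\in S^+$ dominant for $Q$,
\begin{equation*}
\#\big((\cO\cap Y_a)(\QQ)\cap sX\cK\big)\ll(X\|s\|)^\epsilon\,X^{27}\chi(s).
\end{equation*}
\end{Prop}

\textit{Proof}. The map $\xi\mapsto\omega_\xi$ is $Q$-equivariant. Applying root vectors of $U$ to $\xi$ does not increase $\chi(s)$, so we may assume that $\omega=\omega_\xi$ is nonzero and $U$-invariant. It is then an eigenvector for $\hat Q$, so it vanishes nowhere on $\cO$.

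Choose $m_0\in\cO(\QQ)$ and let $Q_1$ be the product of $U$ and the stabilizer of $m_0$. Then $A=\hat Q/Q_1$ is a split torus of rank at most $8$, and there is an equivariant map $\phi:\cO\to A$ whose fibers $\cO_t$ are the $U$-orbits. The function $\nu$ is constant on each fiber. Orbits of a unipotent group on an affine variety are closed, and $Y\times A=\hat Q\times^{Q_1}Y$. It follows that
\begin{equation}\label{eqn-closed}
\cO\to Y\times A\ \text{ is a closed immersion.}
\end{equation}
Dividing $\omega$ by the standard invariant form on $A$ gives a $U$-invariant volume form $\omega_t$ on each $\cO_t$.

We first count points in one fiber. Let $\Omega\subset U(\adele)$ be a compact set that maps onto $[U]$. Since $s$ is dominant, $s^{-1}\Omega s$ stays in a fixed compact set. So there is a box $\cK'$, independent of $s$ and $X$, with $\Omega^{-1}*sX\cK\subset sX\cK'$. We enlarge it so that each $\cK'_p$ is stable under the maximal compact subgroup of $(S\times\Gm)(\QQ_p)$. Now integrate over $u\in[U]$ the number of $m\in\cO_t(\QQ)$ with $u^{-1}*m\in sX\cK'$. Unipotent groups have trivial Galois cohomology and Tamagawa number one, so unfolding gives
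\begin{equation}\label{eqn-fiber}
\#\big(\cO_t(\QQ)\cap sX\cK\big)\le\prod_v\mu_v(t),
\end{equation}
where $\mu_v(t)$ is the $|\omega_t|$-volume of the part of $\cO_t(\QQ_v)$ lying in the $v$-component of $sX\cK'$.

Next we bound the local factors, for those $t$ on whose fiber $\nu=a$. Translating $\cO_t(\RR)$ by a small fixed neighborhood of the identity in $(S\times\Gm)(\RR)$ shows that $\mu_\infty(t)$ is at most $C$ times the integral of $|\omega|$ over $\cO(\RR)\cap sX\cK''_\infty\cap\{|\nu|\le2|a|\}$, for a larger box $\cK''$. Since $s^*\omega=\chi(s)\omega$, Lemma \ref{lem-crofton} gives
\begin{equation}\label{eqn-real}
\mu_\infty(t)\ll|a|X^{27}\chi(s).
\end{equation}

For a prime $p$ and a class $n\in A(\QQ_p)/A(\ZZ_p)$, let $\mu_p[n]$ be the supremum of $\mu_p(t)$ over the $t$ in this class with $\nu=a$, or zero if there are none. The function $\mu_p$ is invariant under the image of the maximal compact subgroup of $(S\times\Gm)(\QQ_p)$. This image has index bounded independently of $p$ in $A(\ZZ_p)$, and $A(\ZZ_p)$ has volume at least $2^{-8}$. Hence $\mu_p[n]$ is at most $C$ times the integral of $|\omega|$ over the points of $\cO(\QQ_p)\cap\cK'_p$ with $|\nu|_p=|a|_p$ and $\phi\in n$. By Lemma \ref{lem-crofton},
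\begin{equation}\label{eqn-allp}
\sum_n\mu_p[n]\le C|a|_p .
\end{equation}

If $p$ is large and $a\in\ZZ_p^\times$, we can do better. By (\ref{eqn-closed}), the points just described with $n$ trivial form $\cO(\ZZ_p)$. The fibers of $\phi$ modulo $p$ are homogeneous spaces of $U$ with connected stabilizers, so they have $p^{\dim\cO_t}$ points. Thus $\mu_p[n]\le1$ for the trivial class. The points with $n$ nontrivial lie in $\tilde\cO(\ZZ_p)\setminus\cO(\ZZ_p)$. This set has $|\omega|$-volume $O(1/p)$, because $\omega$ is regular on the smooth variety $\tilde\cO$. So
\begin{equation}\label{eqn-goodp}
\sum_n\mu_p[n]\le1+C/p .
\end{equation}

Finally we sum over $t$. The points being counted have height at most $R=(X\|s\|)^C$ in $\MM(\QQ)$. After increasing $C$, the same holds for their images under $\nu$ and $\phi$. So only those $t$ that are units at all $p>R$ occur, and for these $\mu_p(t)\le1$ when $p>R$. An element of $A(\QQ)$ is determined up to $2^8$ choices by its classes at all primes. Combining (\ref{eqn-fiber})--(\ref{eqn-goodp}) with the product formula for $a$, the count is
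\begin{equation*}
\ll|a|X^{27}\chi(s)\prod_{p\le R}\sum_n\mu_p[n]\ \ll\ X^{27}\chi(s)\,C^{\#\{p\,:\,|a|_p\ne1\}}\prod_{p\le R}(1+C/p).
\end{equation*}
The last two factors are $O(R^{\epsilon})$ for every $\epsilon>0$. \qed

\subsection{A dichotomy for Borel orbits}\label{section-dichotomy}

The next lemma is a multiplicative analogue of the transversality that makes Hessenberg varieties smooth (cf. \cite{GKM}).

\begin{Lem}\label{lem-transverse}
The $G$-orbit and the $\hat Q$-orbit of any point $m\in Y^\rs$ meet transversally at $m$.
\end{Lem}

\textit{Proof}. Since $\Gm$ moves $\nu$, it suffices to show that $\frakg+\mathfrak q+\mathfrak l_m=\frakh$, where $\mathfrak l_m$ is the Lie algebra of the stabilizer of $m$ in $\bar H$. This is the fixed algebra of the involution $\Ad(m)\theta$. A vector orthogonal to all three for the Killing form lies in $\mathrm{Lie}\,U$ and is negated by both $\theta$ and $\Ad(m)\theta$. So it is nilpotent and lies in the Cartan subalgebra fixed by $\Ad(m)$. Hence it is zero. \qed

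\begin{Prop}\label{prop-dichotomy}
Let $\cO$ be a $\hat Q$-orbit containing a point of $Y^\rs(\QQ)$, and let $\be$ be a simple root of $G$. Then one of the following holds.
\begin{enumerate}
\item[1.] There are $\xi$ and $\chi$ as in Proposition \ref{prop-orbitcount} with $\chi(s)\le\delta(s)/\be(s)$ for all $s\in S^+$.
\item[2.] There is an exceptional cover $E$ such that every point of $(\cO\cap Y^\rs)(\QQ)$ lifts to $E(\QQ)$.
\end{enumerate}
\end{Prop}

\textit{Proof}. Let $\mathfrak n\subset\frakg$ be the span of rational root vectors $\xi_{-\gamma}$ for the negative roots of $G$. Let $Q_\be\supset Q_G$ be the maximal parabolic subgroup whose unipotent radical has as roots the positive $\gamma$ involving $\be$. For a geometric point $m$ of $\cO\cap Y^\rs$, Lemma \ref{lem-transverse} shows that $\mathfrak n\to T_mY/T_m\cO$ is surjective. Let $\mathfrak k_m$ be its kernel.

Case 1: some $\mathfrak k_m$ is not contained in $\mathrm{Lie}\,Q_\be$.

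Then there is a root $\gamma_0$ involving $\be$ such that the $\xi_{-\gamma}$ with $\gamma\ne\gamma_0$ still span $T_mY/T_m\cO$. Choose a basis from among them and let $\xi$ be its wedge product. Then $\omega_\xi$ is nonzero at $m$, and $\chi$ is a product of distinct positive roots other than $\gamma_0$. So $\chi(s)\le\delta(s)/\gamma_0(s)\le\delta(s)/\be(s)$.

Case 2: every $\mathfrak k_m$ is contained in $\mathrm{Lie}\,Q_\be$.

Let $\tilde E$ be the preimage of $Y^\rs$ under the action map $G\times^{Q_G}\tilde\cO\to Y$. The map $\tilde E\to Y^\rs$ is proper, and it is smooth by Lemma \ref{lem-transverse} and the equivariance of the resolution. Its Stein factorization is therefore a $G$-equivariant finite \'etale map $E\to Y^\rs$, and points of $(\cO\cap Y^\rs)(\QQ)$ lift to $E(\QQ)$.

The relative tangent space of $\tilde E\to Y^\rs$ at $[1,m]$, for $m\in\cO$, is $\mathfrak k_m$. So the differential of the projection $\tilde E\to G/Q_\be$ kills the relative tangent bundle on a dense open set, and hence everywhere. Thus each connected component of a fiber $\tilde E_m$ maps to a single point of $G/Q_\be$. If the stabilizer of $m$ preserved a component, it would lie in a conjugate of $Q_\be$, contrary to Lemma \ref{lem-basic}. So $E$ is exceptional. \qed

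We now define special points using the finitely many covers produced by this proposition as $Q$, $\cO$, and $\be$ vary. Let $Y^*\subset Y^\rs(\QQ)$ be the set of points that are not special.

\begin{theorem}\label{thm-cusp}
Let $\cK$ be a box and $\epsilon>0$. For all $a\in\QQ^\times$, $s\in S^+$, and $X\ge2$,
\begin{equation*}
\#\big(Y^*\cap Y_a(\QQ)\cap sX\cK\big)\ll X^{27+\epsilon}\,\delta(s)\,\|s\|^{-1+\epsilon}.
\end{equation*}
\end{theorem}

\textit{Proof}. Choose $Q$ for which $s$ is dominant and $\be$ with $\be(s)=\|s\|$. Every $\hat Q$-orbit that meets $Y^*$ satisfies the first alternative of Proposition \ref{prop-dichotomy}. Apply Proposition \ref{prop-orbitcount} to each of them. \qed

\section{Counting orbits}\label{section-count}

Call $\Phi=\prod_v\Phi_v$ a \textit{test function} if each $\Phi_v$ is a bounded nonnegative function on $Y(\QQ_v)$, with support bounded in $\MM(\QQ_v)$ and continuous outside a closed null set, and if $\Phi_p$ is the characteristic function of $\MM(\ZZ_p)$ for almost all $p$. Put $\Phi_X(m)=\Phi_\infty(X^{-1}\cdot m)\prod_p\Phi_p(m)$.

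\begin{theorem}\label{thm-count}
For every test function $\Phi$,
\begin{equation*}
\limsup_{X\to\infty}X^{-29}\int_{[G]}\sum_{m\in Y^*}\Phi_X(g^{-1}*m)\,dg\ \le\ 4\prod_v\int_{Y(\QQ_v)}\Phi_v .
\end{equation*}
\end{theorem}

The product exists because almost all factors are at most $1+C/p^2$ by Lemma \ref{lem-volume}. By the same lemma, $|\omega_Y|$ defines a Radon measure on $\MM(\QQ_v)$. At the cost of an arbitrarily small increase in the right-hand side, we may therefore replace the finitely many nonstandard $\Phi_v$ by continuous compactly supported majorants on $\MM(\QQ_v)$, locally constant if $v$ is finite. Next let $\Phi'$ be the supremum of the translates of $\Phi$ by a small symmetric neighborhood of the identity in $\bar H(\RR)$. Convolving $\Phi'$ with a smooth probability density on this neighborhood gives a majorant of $\Phi$, which has almost the same integral by uniform continuity. So for the rest of this section we may assume that
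\begin{equation*}
\Phi(m)=\int_{\bar H(\adele)}\psi(h)\,\Phi'(h^{-1}*m)\,dh
\end{equation*}
for a test function $\Phi'$ and a smooth compactly supported probability density $\psi$. Put
\begin{equation*}
\Theta_a(h)=\sum_{m\in Y_a(\QQ)}\Phi_X(h^{-1}*m),\qquad I_a=\int_{Y_a(\adele)}\Phi_X=\int_{Y_a(\adele)}\Phi'_X ,
\end{equation*}
and define $\Theta'_a$ in the same way from $\Phi'$.

By reduction theory there is a compact set $\Omega\subset G(\adele)$ such that $S^+\Omega$ maps onto $[G]$ and
\begin{equation}\label{eqn-siegel}
\int_{[G]}F\ll\int_{S^+}\Big(\sup_{s\Omega}F\Big)\,\delta(s)^{-1}ds
\end{equation}
for every nonnegative function $F$ on $[G]$.

\subsection{Equidistribution}

We use the following case of \cite[Theorem 1.5]{EMMV}. Let $L\subset\bar H$ be a semisimple $\QQ$-subgroup that is geometrically a maximal connected subgroup, with simply connected cover $\tilde L$, and let $h\in\bar H(\adele)$. Let $\mu$ be the image in $[\bar H]$ of the invariant probability measure on $[\tilde L]$, translated on the right by $h$. Let $\mathrm{pr}$ denote averaging over the orbits of the image of $H(\adele)$. Then for all smooth compactly supported $\varphi$ on $[\bar H]$,
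\begin{equation}\label{eqn-emmv}
|\mu(\varphi)-\mu(\mathrm{pr}\,\varphi)|\ll\vol(\mu)^{-\eta_0}\,\mathcal S(\varphi).
\end{equation}
The constants, including $\eta_0>0$, are independent of $L$ and $h$. The Sobolev norm $\mathcal S$ involves finitely many derivatives, weighted by powers of the level and of the height in the cusp. Finally $\vol(\mu)^{-1}$ is the measure of a fixed neighborhood of the identity of $\bar H(\adele)$, for the Haar measure on the acting group that induces $\mu$.

Suppose that $L=L_m$ with $m\in Y_a(\QQ)$ and $a$ not a square, and let $D_a$ be the absolute discriminant of $\QQ(\sqrt a)$. We claim that
\begin{equation}\label{eqn-prasad}
\vol(\mu)\gg D_a^{27/2}.
\end{equation}
Indeed, up to a bounded factor coming from the kernel of $\tilde L\to L$, the number $\vol(\mu)^{-1}$ is the Tamagawa measure of a set $\Omega_\infty\times K_f\subset\tilde L(\adele)$, where $K_f$ is a compact open subgroup. Normalize the measure on $\tilde L(\RR)$ using the Killing form of $\frakh$. The measure of $\Omega_\infty$ is then bounded, since it is at most a constant times the Riemannian volume of a subvariety of bounded degree in a fixed compact subset of $\bar H(\RR)$. The group $K_f$ lies in a product of parahoric subgroups. By Lemma \ref{lem-basic}, $\tilde L$ has type ${}^2A_7$ with quadratic field $\QQ(\sqrt a)$. Prasad's formula \cite[Section 3]{Prasad} expresses the inverse of the measure of such a product as a fixed constant times $D_a^{27/2}$ times local factors that are at least $1$. This gives (\ref{eqn-prasad}).

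\begin{Prop}\label{prop-mainbody}
If $a$ is not a square, there is a nonnegative function $M_a$ on $[G]$ with $\int_{[G]}M_a\le4I_a$ such that for all $s\in S^+$ and $g\in s\Omega$,
\begin{equation*}
\Theta_a(g)=M_a(g)+O\big(D_a^{-\eta_0}\|s\|^CI_a\big).
\end{equation*}
\end{Prop}

\textit{Proof}. Unfolding gives
\begin{equation*}
\int_{[\bar H]}\Theta'_a=\sum_{m\in\bar H(\QQ)\backslash Y_a(\QQ)}\tau(L_m)\int_{\bar H(\adele)*m}\Phi'_X .
\end{equation*}
Let $\ker^1(L_m)$ be the set of locally trivial classes in $H^1(\QQ,L_m)$. The adelic orbit of $m$ contains at most $\#\ker^1(L_m)$ rational orbits, and their stabilizers are inner forms of $L_m$, with the same Tamagawa number. We have $\tau(L_m)\,\#\ker^1(L_m)=\#\Pic L_m$ (\cite[Section 10]{Sansuc}, \cite{Kottwitz}). The group $\Pic L_m$ consists of the rational characters of the kernel of $\tilde L_m\to L_m$. By Lemma \ref{lem-basic}, these are the invariants of $-1$ on $\ZZ/4\ZZ$. Hence
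\begin{equation}\label{eqn-mass}
\int_{[\bar H]}\Theta'_a\le2I_a .
\end{equation}
The same unfolding shows that $\Theta'_a(x)\,dx$ is an integral, with nonnegative weights, of translates of the invariant measures on the spaces $[L_m]$. Each of these is in turn an average of measures $\mu$ as in (\ref{eqn-emmv}).

Put $\varphi_g(x)=\sum_{\gamma\in\bar H(\QQ)}\psi(g^{-1}\gamma x)$, so that $\Theta_a(g)=\int_{[\bar H]}\Theta'_a\varphi_g$. The function $\varphi_g$ has fixed level. Its derivatives, and the height on its support, are $O(\|s\|^C)$. So $\mathcal S(\varphi_g)\ll\|s\|^C$. Now (\ref{eqn-emmv}), (\ref{eqn-prasad}), and (\ref{eqn-mass}) give the stated estimate with
\begin{equation*}
M_a(g)=\int_{[\bar H]}\Theta'_a\cdot\mathrm{pr}\,\varphi_g=\int_{\bar H(\adele)}\psi(h)\,(\mathrm{pr}\,\Theta'_a)(gh)\,dh .
\end{equation*}
This function factors through the quotient of $\bar H(\adele)$ by $\bar H(\QQ)$ and the image of $H(\adele)$, which is a compact abelian group. Its mean there is $\tau(\bar H)^{-1}\int_{[\bar H]}\Theta'_a$. The group $G(\adele)$ maps onto this quotient, because $G$ contains the split maximal torus $S$ of $\bar H$. So $M_a$ has the same mean on $[G]$. Since $\tau(G)=4$ and $\tau(\bar H)=2$, (\ref{eqn-mass}) gives $\int_{[G]}M_a\le4I_a$. \qed

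\subsection{Summing over the fibers}

\textit{Proof of Theorem \ref{thm-count}}. The values of $a$ that occur have bounded denominator and satisfy $0<|a|\ll X^2$. We first show that
\begin{equation}\label{eqn-sumI}
\limsup_{X\to\infty}X^{-29}\sum_aI_a\le\prod_v\int_{Y(\QQ_v)}\Phi_v .
\end{equation}
We have $I_a=X^{27}i_\infty(a/X^2)\prod_pi_p(a)$, where $i_v(a)=\int_{Y_a(\QQ_v)}\Phi_v$. Each $i_v$ is compactly supported, continuous away from $0$, and bounded by Lemma \ref{lem-volume}. Its integral over $\QQ_v$ is $\int_{Y(\QQ_v)}\Phi_v$. If we keep only the primes $p\le M$, then $X^{-29}\sum_aI_a$ becomes a Riemann sum converging to the corresponding partial product. By Lemma \ref{lem-volume} we have $\prod_{p\le M}i_p(a)\ll(\log M)^C$ and
\begin{equation*}
\prod_{p>M}i_p(a)\le(1+C/M)\prod_{p>M,\ p\mid a}(1+C/p).
\end{equation*}
The right-hand side is at least $1$ and has mean $1+O(1/M)$ as $a$ varies. Letting $M\to\infty$ gives (\ref{eqn-sumI}).

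Fix a small $\eta>0$, and let $[G]_0$ be the image of the sets $s\Omega$ with $\|s\|\le X^\eta$. We split the integral in the theorem into three parts. By (\ref{eqn-siegel}) and Theorem \ref{thm-cusp}, the complement of $[G]_0$ contributes
\begin{equation*}
\ll X^{29+\epsilon}\int_{s\in S^+,\ \|s\|>X^\eta}\|s\|^{-1+\epsilon}\,ds\ll X^{29-\eta/2}
\end{equation*}
if $\epsilon$ is small enough. There are $O(X^{3/2})$ values of $a$ that are squares or have $D_a\le X$, and by the same two estimates they contribute $O(X^{57/2+\epsilon})$. By Proposition \ref{prop-mainbody}, the integral over $[G]_0$ for the remaining $a$ is at most
\begin{equation*}
\big(4+O(X^{C\eta-\eta_0})\big)\sum_aI_a .
\end{equation*}
Choose $\eta<\eta_0/C$ and apply (\ref{eqn-sumI}). \qed

\section{Applications to Selmer groups and ranks}\label{section-applications}

We allow finitely many congruence conditions. For each prime $p$, let $\Sigma_p$ be a nonempty compact open subset of $B(\ZZ_p)\setminus p\cdot B(\ZZ_p)$, equal to this whole set for almost all $p$. Let $\cF(X)$ be the set of $b\in\cF$ of height less than $X$ that lie in every $\Sigma_p$, and let $\cF^\gen(X)$ be the subset of generic elements. With $\Sigma_\infty=\{b\in B(\RR)\mid\Ht(b)<1\}$, we have
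\begin{equation}\label{eqn-family}
\#\cF(X)\sim X^{29}\prod_v\vol(\Sigma_v).
\end{equation}
If $a=0$, then $C_b$ has a rational bitangent, so every generic $b$ lies in $B^\rs$. By Proposition \ref{prop-periods} the monodromy group of $J[2]$ is $\Sp_6(\FF_2)$, so the $b$ that are not generic form a thin set. By the large sieve \cite[Chapters 12--13]{Serre}, a thin set contains $O(X^{28+\epsilon})$ integral points of height less than $X$.

\begin{theorem}\label{thm-main}
With notation as above,
\begin{equation*}
\limsup_{X\to\infty}\frac1{\#\cF^\gen(X)}\sum_{b\in\cF^\gen(X)}\#\Sel_2J_b\le6
\qquad\text{and}\qquad
\limsup_{X\to\infty}\frac1{\#\cF(X)}\sum_{b\in\cF(X)}\rank J_b(\QQ)\le\frac52 .
\end{equation*}
\end{theorem}

\textit{Proof}. By Theorem \ref{thm-orbits}, the elements of $\Sel_2J_b$ correspond to the $G(\QQ)$-orbits above $b$ that are soluble at every place. By Proposition \ref{prop-special}, the special orbits contribute at most $2+o(1)$ to the average. Let $n(X)$ be the number of the other such orbits above $\cF^\gen(X)$. We bound it using a suitable test function.

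Each $m\in Y^\rs$ determines a $2$-covering of $J_{\pi(m)}$, and these form a smooth proper family over $Y^\rs$. The point $m$ is soluble exactly when this covering has a rational point. So the soluble locus is open and closed in $Y^\rs(\QQ_v)$. In particular, over $\RR$ it is stable under positive scaling.

Fix a large $M$, and let $v$ be $\infty$ or a prime at most $M$. By part 4 of Lemma \ref{lem-basic}, there is a continuous compactly supported $\Psi_v\ge0$ on $\MM(\QQ_v)$ whose orbital integral $O_v(m)=\int_{G(\QQ_v)}\Psi_v(g^{-1}*m)\,dg$ is at least $1$ for all $m\in Y^\rs(\QQ_v)$ above $\Sigma_v$. The action of $G$ on $Y^\rs$ is proper, so $O_v$ is finite and continuous. Let $\Phi_v$ equal $\Psi_v/O_v$ at the soluble points above $\Sigma_v$ and zero elsewhere. Its orbital integrals at these points equal $1$, so Lemma \ref{lem-jacobian} and Theorem \ref{thm-orbits} give
\begin{equation*}
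\int_{Y(\QQ_v)}\Phi_v=|c|_v\int_{\Sigma_v}\frac{\#\big(J_b(\QQ_v)/2J_b(\QQ_v)\big)}{\#J_b(\QQ_v)[2]}\,db=|c|_v\,|2|_v^{-3}\vol(\Sigma_v).
\end{equation*}
For $p>M$, let $\Phi_p$ be the characteristic function of $\MM(\ZZ_p)$. Its integral is at most $1+C/p^2$. By part 2 of Theorem \ref{thm-orbits}, its orbital integral on a soluble orbit above $B(\ZZ_p)$ is at least $\vol G(\ZZ_p)=1+O(p^{-2})$.

Each orbit counted by $n(X)$ has trivial stabilizer in $G(\QQ)$, because $b$ is generic. So it contributes at least $\prod_{p>M}\vol G(\ZZ_p)$ to the integral in Theorem \ref{thm-count}. That theorem and the product formula give
\begin{equation*}
\limsup_{X\to\infty}X^{-29}n(X)\le4\big(1+O(1/M)\big)\prod_v\vol(\Sigma_v).
\end{equation*}
Letting $M\to\infty$ and using (\ref{eqn-family}), we obtain the bound $4+2=6$.

Now put $r_b=\dim_{\FF_2}\Sel_2J_b$, so that $\rank J_b(\QQ)\le r_b$. Since $r\le1+2^r/4$ for all integers $r\ge0$, the average of $r_b$ over $\cF^\gen(X)$ is at most $5/2+o(1)$. For any $b\in\cF(X)$, the product of the primes of bad reduction is at most $X^C$. The field $\QQ(J_b[2])$ has bounded degree, so its discriminant and class number are at most $X^C$. Kummer theory over this field then gives $r_b\ll\log X$. Thus the $b$ that are not generic contribute $O(X^{28+\epsilon})$ to the sum of the ranks. \qed

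\begin{Cor}
The set of $b\in\cF$ with $\rank J_b(\QQ)\le2$, to which Chabauty's method applies, has lower density at least $2/7$. There is an $\eta>0$ such that the set of $b\in\cF$ with $\#C_b(\QQ)\ge n$ has upper density $O(n^{-\eta})$.
\end{Cor}

\textit{Proof}. If the curves of rank at least three have upper density $x$, then $8x+(1-x)\le6$, so $x\le5/7$. By \cite{DGH}, we have $\#C_b(\QQ)\le C^{1+\rank J_b(\QQ)}$ for an absolute constant $C$. The second claim follows from this, Theorem \ref{thm-main}, and Markov's inequality. \qed

\begin{remark}
Two questions remain open. Proving that the average size of the Selmer group equals $6$ by this method would need a tail estimate for points of $Y$ whose discriminant is divisible by the square of a large prime. We also have not bounded the total size of the Selmer groups over the thin set of $b$ that are not generic, although this set has no effect on the average rank.
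\end{remark}

\begin{thebibliography}{EMMV}

\bibitem[BG]{BG} M. Bhargava and B. H. Gross, \emph{The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point}, in Automorphic representations and $L$-functions, Tata Inst. Fund. Res., 2013, 23--91.

\bibitem[BS]{BS} M. Bhargava and A. Shankar, \emph{Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves}, Ann. of Math. 181 (2015), 191--242.

\bibitem[BSW]{BSW} M. Bhargava, A. Shankar, and X. Wang, \emph{Geometry-of-numbers methods over global fields II: Coregular representations}, arXiv:2604.16978.

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. 244 (1979), 105--134.

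\bibitem[DGH]{DGH} V. Dimitrov, Z. Gao, and P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021), 237--298.

\bibitem[DO]{DO} I. Dolgachev and D. Ortland, \emph{Point sets in projective spaces and theta functions}, Ast\'erisque 165 (1988).

\bibitem[EMMV]{EMMV} M. Einsiedler, G. Margulis, A. Mohammadi, and A. Venkatesh, \emph{Effective equidistribution and property $(\tau)$}, J. Amer. Math. Soc. 33 (2020), 223--289.

\bibitem[EO]{EO} A. Eskin and H. Oh, \emph{Representations of integers by an invariant polynomial and unipotent flows}, Duke Math. J. 135 (2006), 481--506.

\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz, and R. MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory 10 (2006), 130--146.

\bibitem[Kot]{Kottwitz} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988), 629--646.

\bibitem[KS]{KS} A. Kumar and T. Shioda, \emph{Multiplicative excellent families of elliptic surfaces of type $E_7$ or $E_8$}, Algebra Number Theory 7 (2013), 1613--1641.

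\bibitem[Lag]{Laga} J. Laga, \emph{Graded Lie algebras, compactified Jacobians and arithmetic statistics}, arXiv:2204.02048.

\bibitem[Lek]{Lek} H. van der Lek, \emph{The homotopy type of complex hyperplane complements}, Ph.D. thesis, Nijmegen, 1983.

\bibitem[Loo1]{Loo93} E. Looijenga, \emph{Cohomology of $\mathcal M_3$ and $\mathcal M_3^1$}, Contemp. Math. 150 (1993), 205--228.

\bibitem[Loo2]{Loo98} E. Looijenga, \emph{Affine Artin groups and the fundamental groups of some moduli spaces}, arXiv:math/9801117.

\bibitem[PR]{PR} B. Poonen and E. Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. 25 (2012), 245--269.

\bibitem[Pra]{Prasad} G. Prasad, \emph{Volumes of $S$-arithmetic quotients of semi-simple groups}, Publ. Math. IH\'ES 69 (1989), 91--117.

\bibitem[Ric]{Richardson} R. W. Richardson, \emph{Orbits, invariants, and representations associated to involutions of reductive groups}, Invent. Math. 66 (1982), 287--312.

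\bibitem[Rom]{Romano} B. Romano, \emph{On central extensions and simply laced Lie algebras}, arXiv preprint, December 2019.

\bibitem[RT]{RT} B. Romano and J. A. Thorne, \emph{$E_8$ and the average size of the 3-Selmer group of the Jacobian of a pointed genus-2 curve}, Proc. Lond. Math. Soc. 122 (2021), 678--723.

\bibitem[San]{Sansuc} J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. 327 (1981), 12--80.

\bibitem[Ser]{Serre} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem[SSS]{SSS} A. Shankar, A. Siad, and A. A. Swaminathan, \emph{Counting integral points on symmetric varieties with applications to arithmetic statistics}, arXiv:2304.01050.

\bibitem[Ste]{Steinberg} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965), 49--80.

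\bibitem[Tho]{Tho16} J. A. Thorne, \emph{Arithmetic invariant theory and 2-descent for plane quartic curves}, with an appendix by T. Kaletha, Algebra Number Theory 10 (2016), 1373--1413.

\end{thebibliography}

\end{document}
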